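# Pólya's conjecture for convex domains in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pólya conjectured that the Dirichlet eigenvalue counting function of a Euclidean domain never exceeds the leading term of Weyl's law. Filonov, Levitin, Polterovich and Sher proved this for balls. We prove it for all convex domains in every sufficiently large dimension $d$, with a negative second term of the correct order. The main step is a two-term Weyl formula which is uniform in the domain and in the frequency. For arbitrary bounded domains, we show that the conjecture holds up to a factor $1+O(d^{-1/4})$, whereas the Berezin–Li–Yau factor tends to $e$. The proofs use neither separation of variables nor computer assistance.

## §1. Weyl's law and Pólya's conjecture

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded open set, and let $0<\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of its Dirichlet Laplacian $H_\Omega$. Put
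$$\mathcal N_\Omega(\lambda):=\#\{n:\lambda_n\le\lambda^2\},\qquad C_d:=\frac1{(4\pi)^{d/2}\,\Gamma(\frac d2+1)},\qquad C_{\mathrm b,d}:=\frac{C_{d-1}}4 .$$
By Weyl's law, $\mathcal N_\Omega(\lambda)\sim C_d|\Omega|\lambda^d$ as $\lambda\to\infty$. If $\Omega$ is smooth and its periodic billiard trajectories have measure zero, the next term is $-C_{\mathrm b,d}|\partial\Omega|\lambda^{d-1}$ [Ivr]. Pólya's conjecture [Pól54] is the inequality
$$\mathcal N_\Omega(\lambda)\le C_d|\Omega|\lambda^d\qquad\text{for all }\lambda>0.\tag{1.1}$$

Pólya proved (1.1) for tiling domains [Pól61], and Laptev showed that it passes to suitable Cartesian products [Lap]. Filonov, Levitin, Polterovich and Sher proved it for balls of every dimension [FLPS23, Theorem 1.2]. That result has since been sharpened [GMWZ], extended to spherical shells [Li26b], and complemented by its Neumann analogue [Li26a, FLPS26]. Further examples include thin products [HW] and certain domains with small pieces removed [JL]. Very recently, Tang and Wang proved (1.1) for all simply connected planar domains [TW].

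For $d\ge3$ the known examples all have a special structure, and (1.1) has remained open for convex domains. For these, Frank and Larson proved the analogue of (1.1) for Riesz means of some order less than one [FL]. For arbitrary domains, the Berezin–Li–Yau inequality [Ber, LY] gives (1.1) with the extra factor $(1+2/d)^{d/2}$, which tends to $e$. This factor was recently lowered in [WX].

To state our results, denote the ratio of the two Weyl terms by
$$q=q_\Omega(\lambda):=\frac{C_{\mathrm b,d}\,|\partial\Omega|}{C_d\,|\Omega|\,\lambda}.$$

**Theorem 1.1.** *There is an absolute constant $d_0$ such that Pólya's conjecture holds for every bounded convex domain $\Omega\subset\mathbb R^d$ with $d\ge d_0$. More precisely, for all $\lambda>0$,*
$$\mathcal N_\Omega(\lambda)\le\Big(1-\tfrac13\min\{1,q\}\Big)\,C_d|\Omega|\lambda^d .$$

Thus, as soon as $q\le1$, one may subtract a third of the second Weyl term from the right-hand side of (1.1). When $q$ is small and $d$ is large, almost all of that term may be subtracted.

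**Theorem 1.2.** *There is an absolute constant $C$ such that, for $d\ge d_0$, every bounded convex domain $\Omega\subset\mathbb R^d$, and all $\lambda>0$,*
$$\Big|\mathcal N_\Omega(\lambda)-C_d|\Omega|\lambda^d+C_{\mathrm b,d}|\partial\Omega|\lambda^{d-1}\Big|\le C\big(q+d^{-1/5}\big)\,C_{\mathrm b,d}|\partial\Omega|\lambda^{d-1}.$$

No smoothness or dynamical condition is imposed here. Unlike the uniform remainder bound for convex domains in [FL], this one contains no logarithm.

Without convexity, we prove that the conjecture is asymptotically true as the dimension grows.

**Theorem 1.3.** *There is an absolute constant $C$ such that, for every $d\ge2$, every bounded open set $\Omega\subset\mathbb R^d$, and all $\lambda>0$,*
$$\mathcal N_\Omega(\lambda)\le\big(1+Cd^{-1/4}\big)\,C_d|\Omega|\lambda^d .$$

We know of no earlier bound for arbitrary domains in which the factor tends to $1$. Freitas [Fre] observed that every domain satisfies Pólya's inequality for a number of eigenvalues which is exponential in $d$. Our proof gives a superexponential number.

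**Corollary 1.4.** *There is an absolute constant $c>0$ such that $\lambda_n>(n/(C_d|\Omega|))^{2/d}$ for every bounded open set $\Omega\subset\mathbb R^d$ and every $n\le(cd^{3/4})^d$.*

**Remark 1.5.** These results fall short of the full conjecture. We do not prove (1.1) for convex domains with $3\le d<d_0$ or for general non-convex domains, and we do not treat the Neumann problem. The constant $d_0$ is effective, but we have not computed it, and our proof would give a very large value. In particular, Theorem 1.1 contains the Dirichlet theorem of [FLPS23] only for $d\ge d_0$.

**Plan of the paper.** In §2 we combine the sum rules of Harrell and Stubbe [HS] with a dimension-free bound on the derivative of the heat trace. Theorem 1.3 is proved in §3. In §4 we state two results on smoothed counting functions of convex domains, which are proved in §5 and §6. The remaining proofs are in §7.

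## §2. Sum rules and the heat trace

The letters $C$ and $c$, without subscripts, denote positive absolute constants which may change from line to line. All the statements are scale invariant, so we fix
$$\lambda^2=a:=\frac d2,\qquad N=N(\Omega):=\mathcal N_\Omega(\sqrt a),\qquad \gamma:=C_da^a,\qquad W=W(\Omega):=\gamma|\Omega| .$$
Stirling's formula and the inequality $(E/a)^{a-1}e^{a-E}\le e$ give
$$e^{-Cd}\le\gamma\le1,\qquad e^a(4\pi)^{-a}\le C\sqrt a\,\gamma,\qquad e^{a-E}\,\mathrm d(C_dE^a)\le e\gamma\,\mathrm dE.\tag{2.1}$$

Write $E_j=\lambda_j$, let $u_j$ be real orthonormal eigenfunctions, and set
$$p_{jk}:=\int_\Omega u_j\nabla u_k=-p_{kj}\in\mathbb R^d .$$
For $f\in C^3[0,\infty)$ define
$$\mathcal Tf(E,E'):=\frac{f'(E)+f'(E')}2-\frac{f(E')-f(E)}{E'-E}=\frac1{2(E'-E)}\int_E^{E'}(t-E)(E'-t)f'''(t)\,\mathrm dt,\tag{2.2}$$
with $\mathcal Tf(E,E):=0$. The following identity is a form of the trace identities of [HS].

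**Lemma 2.1.** *If $f$ and $f'$ decay exponentially, then*
$$\sum_j\big(E_jf'(E_j)+af(E_j)\big)=\sum_{j,k}|p_{jk}|^2\,\mathcal Tf(E_j,E_k).$$

*Proof.* Since $-\Delta(xu_j)=E_jxu_j-2\nabla u_j$, we have $(E_k-E_j)\int xu_ku_j=-2p_{kj}$. Hence $p_{kj}=0$ if $E_k=E_j$, and Parseval's identity gives
$$\sum_k|p_{kj}|^2=E_j,\qquad \sum_{k:\,E_k\ne E_j}\frac{|p_{kj}|^2}{E_k-E_j}=-\frac12\int_\Omega u_j\,x\cdot\nabla u_j=\frac a2 .$$
The sum of the absolute values in the second series is at most $\frac12\|xu_j\|\sqrt{E_j}$. Insert the first expression in (2.2) and use the symmetry in $j$ and $k$. ∎

Let $\mathcal T_0:=-\mathcal Tf$ for $f(E)=e^{-E}$. By (2.2), $\mathcal T_0\ge0$, and
$$\mathcal T_0(E,E')\ge c\,e^{-\min\{E,E'\}}\qquad\text{if }|E-E'|\ge\tfrac12 .\tag{2.3}$$
Let $k_t(x,y)$ be the Dirichlet heat kernel and $g_t(x-y)$ the free one, so that $0\le k_t\le g_t$. Define the *heat deficit* $D=D(\Omega)\in[0,1)$ by
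$$\sum_je^{-E_j}=(1-D)(4\pi)^{-a}|\Omega| .$$

By Lemma 2.1, $\sum_j(E_j-a)e^{-E_j}\ge0$. This is the monotonicity of $t^a\operatorname{tr}e^{-tH_\Omega}$ found in [HS]. We need a bound in the opposite direction, which we prove by interpolation along the heat flow, in the manner of [BGL].

**Proposition 2.2.** *For every bounded open set,*
$$\sum_{j,k}|p_{jk}|^2\,\mathcal T_0(E_j,E_k)\le2D\,(4\pi)^{-a}|\Omega|\le Ce^{-a}\sqrt a\,DW .$$

*Proof.* Put $\nabla_+:=\nabla_x+\nabla_y$. The coefficient of $u_j(x)u_k(y)$ in $\nabla_+k_s$ is $(e^{-sE_k}-e^{-sE_j})p_{jk}$. Parseval's identity and integration in $s$ give
$$2\sum_{j,k}|p_{jk}|^2\,\mathcal T_0(E_j,E_k)=\int_0^1\!\iint_{\Omega\times\Omega}\nabla_+k_s\cdot\nabla_+k_{1-s}\,\mathrm dx\,\mathrm dy\,\mathrm ds .$$
Write $k_s=g_s\phi_s$, where $0\le\phi_s\le1$. Since $\nabla_+g_s=0$, we have $\nabla_+k_s=g_s\nabla_+\phi_s$. By the Cauchy–Schwarz inequality and the symmetries $s\leftrightarrow1-s$ and $x\leftrightarrow y$, the right-hand side is at most
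$$4\int_0^1\!\iint g_sg_{1-s}|\nabla_y\phi_s|^2\,\mathrm dx\,\mathrm dy\,\mathrm ds.\tag{2.4}$$

Fix $x\in\Omega$, and consider
$$I(s):=\int_\Omega g_sg_{1-s}\phi_s^2\,\mathrm dy=\int_\Omega k_s^2\,\frac{g_{1-s}}{g_s}\,\mathrm dy,\qquad 0<s<1 .$$
Abbreviate $g=g_s$, $\tilde g=g_{1-s}$, $\phi=\phi_s$. Since $\phi(x,\cdot)\in H^1_0(\Omega)$, the heat equation and integration by parts yield
$$I'(s)=-2\int\nabla(g\phi)\cdot\nabla(\tilde g\phi)-\int\phi^2(g\Delta\tilde g+\tilde g\Delta g)=-2\int g\tilde g|\nabla\phi|^2 .$$
Moreover, $I(s)\le g_1(0)$, and $I(s)\to g_1(0)\phi_1(x,x)^2$ as $s\to1$. Therefore
$$\int_0^1\!\int_\Omega g_sg_{1-s}|\nabla_y\phi_s|^2\,\mathrm dy\,\mathrm ds\le\tfrac12g_1(0)\big(1-\phi_1(x,x)^2\big)\le g_1(0)-k_1(x,x).$$
Integrating in $x$ bounds (2.4) by $4D(4\pi)^{-a}|\Omega|$. The second inequality follows from (2.1). ∎

## §3. Proof of Theorem 1.3

Fix a smooth non-increasing function $\theta$ on $\mathbb R$ with $\theta(t)+\theta(-t)=1$ and $\theta(t)=0$ for $t\ge\frac14$. For $T\ge1$ put
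$$\Theta_T(E):=\theta\big(T((E/a)^a-1)\big),\qquad S_T(\Omega):=\sum_j\Theta_T(E_j).$$
The function $\Theta_T$ decreases from $1$ to $0$ within the interval $|E-a|\le\frac1{2T}$, and
$$|\Theta_T^{(m)}|\le CT^m\quad(m\le3),\qquad\int_0^\infty\Theta_T\,\mathrm d(E^a)=a^a .$$
The smoothed count $S_T$ is monotone under inclusion of domains. By scaling,
$$S_T(\beta^{-1}\Omega)\le N(\Omega)\le S_T(\beta\Omega),\qquad\text{where }\beta:=(1+1/T)^{1/d}.\tag{3.1}$$

**Proposition 3.1.** *For every bounded open set and every $T\ge1$,*
$$|S_T-(1-D)W|\le CT^2a^{-1/2}DW .$$

*Proof.* Let $F(E):=\Theta_T(E)-\frac{a^a}{\Gamma(a+1)}e^{-E}$. Then $\sum_jF(E_j)=S_T-(1-D)W$ and $\int_0^\infty F\,\mathrm d(E^a)=0$. Hence the function
$$f(E):=\int_0^1F(tE)\,t^{a-1}\,\mathrm dt=-\int_1^\infty F(tE)\,t^{a-1}\,\mathrm dt$$
solves $Ef'+af=F$, and $f,f'$ decay exponentially. We claim that
$$|f'''(E)|\le CT^2a^{-1}e^{a-E}.\tag{3.2}$$

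Differentiate the first integral if $E\le a+1$, and the second one otherwise. The term with $\Theta_T$ contributes only if $a-\frac12\le E\le a+1$, and then at most $\|\Theta_T'''\|_{L^1}/E\le CT^2/a$. In both cases the exponential term contributes at most
$$\frac{a^a}{\Gamma(a+1)}\,e^{-E}\int_0^\infty(1+t)(te^{1-t})^{a+1}\,\mathrm dt\le\frac{Ce^a}{\sqrt a}\,e^{-E}\,\frac1{\sqrt a}.$$
This proves (3.2). By (2.2), it follows that $|\mathcal Tf|\le CT^2a^{-1}e^a\,\mathcal T_0$. Now apply Lemma 2.1 and Proposition 2.2. ∎

*Proof of Theorem 1.3.* Applying Proposition 3.1 to $\beta\Omega$ and using (3.1), we get
$$N\le\Big(1+\frac1T\Big)\Big(1-\big(1-CT^2a^{-1/2}\big)D(\beta\Omega)\Big)W.\tag{3.3}$$
If $d$ is large, take $T=ca^{1/4}\ge1$ with $c$ so small that $CT^2a^{-1/2}\le\frac12$. Then
$$N\le\Big(1+\frac1T\Big)\Big(1-\frac12D(\beta\Omega)\Big)W,\qquad T=ca^{1/4}.\tag{3.4}$$
In the finitely many remaining dimensions, take $T=1$ in (3.3). ∎

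## §4. From smoothed counting functions towards Pólya's conjecture

From now on $\Omega$ is convex, and $d$ exceeds a sufficiently large absolute constant. Let $r$ be the inradius of $\Omega$, and put
$$\ell=\ell(\Omega):=\frac{|\Omega|}{|\partial\Omega|},\qquad M=M(\Omega):=\gamma|\partial\Omega|=\frac W\ell,\qquad\widetilde W=\widetilde W(\Omega):=W-\frac{\sqrt\pi}2M .$$
Since $\Gamma(a+1)/\Gamma(a+\frac12)=\sqrt a\,(1+O(1/d))$, we have
$$C_{\mathrm b,d}\,a^{a-1/2}=\frac{\sqrt\pi}2\,\gamma\,\big(1+O(1/d)\big),\qquad q=\frac{\sqrt\pi}{2\ell}\big(1+O(1/d)\big).\tag{4.1}$$

Let $\varrho$ be the signed distance to $\partial\Omega$, negative inside. It is convex, and $|\nabla\varrho|=1$ almost everywhere. Put $\Omega_s:=\{\varrho<s\}$. We use the following standard facts [Sch].

Surface area is monotone under inclusion of convex sets. The function $s\mapsto|\Omega_s|$ is log-concave and has derivative $|\partial\Omega_s|$. Hence, for $s\ge0$,
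$$\ell(\Omega_s)\ge\ell,\qquad|\partial\Omega_s|\le e^{s/\ell}|\partial\Omega|,\qquad|\Omega_{-s}|\ge|\Omega|-s|\partial\Omega|.\tag{4.2}$$
We have $\ell\le r\le d\ell$. Comparing $\Omega_s$ with dilates of $\Omega$ about an incentre gives
$$\big||\partial\Omega_s|-|\partial\Omega|\big|\le Cd\,\frac{|s|}r\,|\partial\Omega|\qquad\text{for }|s|\le r/d.\tag{4.3}$$

Two-term bounds on the heat trace of convex domains go back to [vdB]. We need a version with dimension-free constants.

**Lemma 4.1.** *For every bounded convex domain,*
$$\frac{\sqrt\pi}{2\ell}-\frac1{2\ell^2}\le D\le\frac{\sqrt\pi}{2\ell},\qquad D\ge\frac38\min\Big\{1,\frac1\ell\Big\}.$$

*Proof.* Let $\mathcal C$ be the convex hull of a Brownian bridge from $0$ to $0$, of duration $1$ and with generator $\Delta$. Put $V(t):=|\{x:x+t\mathcal C\subset\Omega\}|$. By the Feynman–Kac formula, $1-D=\mathbb E\,V(1)/|\Omega|$.

The function $V$ is log-concave by the Brunn–Minkowski inequality. Let $m_{\mathcal C}$ be the support function of $\mathcal C$. By Aleksandrov's variational lemma [Sch, §7.5], as long as $V(t)>0$, the right derivative of $V$ is $-\int m_{\mathcal C}(\nu)$. Here the integral is taken over the boundary of $\{x:x+t\mathcal C\subset\Omega\}$, with outer unit normal $\nu$. This integral is $d$ times a mixed volume, so it is largest at $t=0$. Consequently,
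$$1-\frac Y\ell\le\frac{V(1)}{|\Omega|}\le e^{-Y/\ell},\qquad Y:=\frac1{|\partial\Omega|}\int_{\partial\Omega}m_{\mathcal C}(\nu).$$

For a fixed unit vector $\nu$, the reflection principle gives $\mathbb P(m_{\mathcal C}(\nu)>t)=e^{-t^2}$. Thus $\mathbb EY=\sqrt\pi/2$ and $\mathbb EY^2\le1$, which gives the first pair of bounds. The last bound follows for $\ell\ge1$ because $(\sqrt\pi-1)/2>3/8$. For $\ell\le1$, use $D\ge\mathbb E(1-e^{-Y})\ge(\sqrt\pi-1)/2$. ∎

Proposition 3.1 and Lemma 4.1 give
$$|S_1-\widetilde W|\le C\big(d^{-1/2}+\ell^{-1}\big)M.\tag{4.4}$$
To recover $N$ from (3.1) with an error much smaller than $M$, we must increase $T$ from $1$ to well beyond $\ell$. The next two theorems do this. Define
$$K:=\sup_\Omega\frac{|N(\Omega)-W(\Omega)|}{M(\Omega)},$$
where the supremum is over all bounded convex domains in $\mathbb R^d$. We show in §7 that $K$ is finite.

**Theorem 4.2.** *Let $\Omega$ be smooth and convex with $\ell\ge1$. Let $0<\sigma\le1$, and let $T\ge1$ be a power of $2$. Then*
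$$\frac1\sigma\int_0^\sigma\big|S_{2T}(\Omega_s)-S_T(\Omega_s)\big|\,\mathrm ds\le\frac{C(1+K)}{\sigma\sqrt d}\,M(\Omega).$$

**Theorem 4.3.** *There is an absolute constant $A$ such that $|S_T-\widetilde W|\le CM/d$ for every bounded convex domain and every $T$ with $1\le T\le r/d^A$.*

**Remark 4.4.** The following heuristic, which is not used in the proofs, explains the factor $d^{-1/2}$. Oscillations of the counting function come from closed billiard trajectories. In high dimensions a typical reflection turns the velocity through an angle of order $d^{-1/2}$, so a trajectory needs about $\sqrt d$ such reflections to close up. Each reflection, on the other hand, contributes a fixed amount to the negative boundary term.

Theorem 4.2 makes this quantitative for one doubling of $T$. Theorem 4.3 ensures that only $O(\log d)$ doublings are needed.

## §5. Proof of Theorem 4.2

We may assume that $K<\infty$. Write $J_\delta:=[a-\delta,a+\delta]$, and let $E_j$, $u_j$, $p_{jk}$ refer to $\Omega_s$. Put $\psi_j:=\partial_\nu u_j$ and
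$$\Psi_s(\delta):=\sum_{E_j\in J_\delta}\int_{\partial\Omega_s}\psi_j^2,\qquad Q_s(\delta):=\sum_{E_j\in J_{1/T}}\ \sum_{E_k\in J_\delta}(E_k-E_j)^2|p_{jk}|^2 .$$

**Lemma 5.1.** *For $1/T\le\delta\le1$,*
$$\int_0^\sigma Q_s(\delta)\,\mathrm ds\le C\sqrt a\,\delta^{3/2}\,T^{-1/2}(1+K)M .$$

*Proof.* The function $\nabla u_k$ solves the eigenvalue equation and equals $\nu\psi_k$ on the boundary. Green's formula therefore gives $(E_k-E_j)p_{jk}=\int_{\partial\Omega_s}\nu\,\psi_j\psi_k$. Hence
$$Q_s(\delta)=\int_{\partial\Omega_s}\ \sum_{E_j\in J_{1/T}}\sum_{E_k\in J_\delta}\big((E_k-a)-(E_j-a)\big)\big(\nu(x)\cdot p_{jk}\big)\,\psi_j(x)\psi_k(x).$$
For a fixed $x$, the matrix $(\nu(x)\cdot p_{jk})$ is a compression of the derivative in one fixed direction. It acts on functions satisfying $\|\nabla u\|^2\le(a+1)\|u\|^2$, so its norm is at most $\sqrt{a+1}$. By the Cauchy–Schwarz inequality,
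$$Q_s(\delta)\le2\delta\sqrt{a+1}\;\Psi_s(1/T)^{1/2}\,\Psi_s(\delta)^{1/2}.\tag{5.1}$$

We estimate $\Psi_s$ by spectral averaging, as in Wegner's estimate [Weg]. The eigenvalues $E_j(s)$ are decreasing Lipschitz functions of $s$. By Hadamard's formula [Hen, §2.5], for almost every $s$ the eigenfunctions can be chosen so that $E_j'(s)=-\int_{\partial\Omega_s}\psi_j^2$. Changing variables in each term, we obtain
$$\int_0^\sigma\Psi_s(\delta)\,\mathrm ds=\int_{J_\delta}\Big(\mathcal N_{\Omega_\sigma}(\sqrt E)-\mathcal N_\Omega(\sqrt E)\Big)\,\mathrm dE .$$

By scaling and the definition of $K$,
$$\big|\mathcal N_\Omega(\sqrt E)-(E/a)^aW\big|\le CKM\qquad\text{for }E\in J_1,$$
and likewise for $\Omega_\sigma$. By (4.2), both $M(\Omega_\sigma)$ and $W(\Omega_\sigma)-W(\Omega)$ are at most $eM$. Thus $\int_0^\sigma\Psi_s(\delta)\,\mathrm ds\le C\delta(1+K)M$, and the same holds with $1/T$ in place of $\delta$. Integrate (5.1) and use the Cauchy–Schwarz inequality again. ∎

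*Proof of Theorem 4.2.* Let $F:=\Theta_{2T}-\Theta_T$ and $f(E):=E^{-a}\int_0^EF(t)\,t^{a-1}\,\mathrm dt$. Then $Ef'+af=F$. Since $\int F\,\mathrm d(E^a)=0$, the function $f$ is supported in $J_{1/(2T)}$, and $|f|\le C/(aT)$. The differential equation then gives $|f^{(m)}|\le CT^{m-1}/a$ for $m\le3$. By (2.2),
$$|\mathcal Tf(E,E')|\le\frac Ca\min\big\{1,T^2(E-E')^2\big\},$$
and $\mathcal Tf(E,E')=0$ unless $E$ or $E'$ belongs to $J_{1/(2T)}$.

Suppose that $E\in J_{1/(2T)}$. If $E'\notin J_1$, the minimum above is at most $Ce^a\mathcal T_0(E,E')$, by (2.3). Otherwise, let $\delta$ be the smallest of the numbers $1/T,2/T,4/T,\dots,1$ for which $E'\in J_\delta$. Then the minimum is at most $16(E-E')^2/\delta^2$.

Lemma 2.1 and Proposition 2.2 now give
$$\big|S_{2T}(\Omega_s)-S_T(\Omega_s)\big|\le\frac Ca\Big(\sqrt a\,D(\Omega_s)W(\Omega_s)+\sum_\delta\delta^{-2}Q_s(\delta)\Big).$$
By Lemma 4.1 and (4.2), $D(\Omega_s)W(\Omega_s)\le CM$. It remains to average over $s$, apply Lemma 5.1, and note that $\sum_\delta(\delta T)^{-1/2}\le C$. ∎

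## §6. Proof of Theorem 4.3

Put $h:=r^{1/32}$, so that $h\ge d^{A/32}$. In this section $X\lesssim Y$, or $X=\widetilde O(Y)$, means that $|X|\le Cd^CY$ with $C$ independent of $A$. A quantity is *negligible* if it is $O(e^{-h})$. For large $A$, a bound $e^{-ch^2}$ absorbs all factors of the form $r^{Cd}$ and $e^{Cdh}$. By (2.1) and the inequality $|\Omega|\le r|\partial\Omega|$, a negligible quantity multiplied by $|\Omega|$ is $\widetilde O(M/h)$.

Write $\Theta=\Theta_T$, and let
$$\kappa(t):=(2\pi)^{-d}\int_{\mathbb R^d}\Theta(|\xi|^2)\,e^{it\xi_1}\,\mathrm d\xi .$$
This even function is the Fourier transform of $\xi_1\mapsto\frac{C_{d-1}}{2\pi}\int(-\Theta'(E))(E-\xi_1^2)_+^{a-1/2}\,\mathrm dE$. Hence
$$\kappa(0)=\gamma,\qquad|\kappa'|\le\sqrt d\,\gamma,\qquad|\kappa(t)|\lesssim\gamma(1+|t|)^{-2}.$$
By Fourier inversion and (4.1),
$$\int_0^\infty\kappa(2t)\,\mathrm dt=C_{\mathrm b,d}\int_0^\infty\Theta\,\mathrm d(E^{a-1/2})=\frac{\sqrt\pi}2\,\gamma\,\big(1+O(1/d)\big).$$
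It is therefore enough to prove that
$$S_T(\Omega)=W-|\partial\Omega|\int_0^\infty\kappa(2t)\,\mathrm dt+\widetilde O\Big(\big(h^{-1/2}+(T/r)^{1/4}\big)M\Big),\tag{6.1}$$
and then to choose $A$ large.

Near the boundary we compare with a half-space. In the interior we follow each wave packet forwards or backwards, according to which flight is long. The use of direction-dependent propagation times goes back to Seeley [See].

We need two standard tools. The first is a Tauberian lemma.

**Lemma 6.1.** *Let $\mu,\mu_0$ be finite positive measures on $[0,\infty)$ with $\mu_0\le m\,\mathrm dE$. Suppose that $\big|\int e^{-itE}\,\mathrm d(\mu-\mu_0)\big|\le\varepsilon$ for $|t|\le\tau$, where $\tau\ge1$. Then*
$$\Big|\int\Theta(E)\,e^{E-a}\,\mathrm d(\mu-\mu_0)\Big|\le\frac{Cm}\tau\min\Big\{1,\frac T\tau\Big\}+C\varepsilon\tau .$$

*Proof.* Extend $\Theta$ by $1$ to $E<0$, and put $\varphi:=\Theta e^{E-a}$. Then $\|\varphi\|_1+\|\varphi'\|_1\le C$ and $\|\varphi''\|_1\le CT$. Fix an even Schwartz function $\zeta\ge0$ with $\zeta(0)>0$, $\int\zeta=1$ and $\operatorname{supp}\hat\zeta\subset[-1,1]$. Let $\zeta_\tau:=\tau\zeta(\tau\,\cdot)$.

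We have $|(\mu-\mu_0)*\zeta_\tau|\le C\varepsilon\tau$. Thus $\varphi*\zeta_\tau$ contributes at most $C\varepsilon\tau$ to the integral. Also, both measures assign mass at most $C(m/\tau+\varepsilon)$ to any interval of length $1/\tau$. Finally,
$$\varphi-\varphi*\zeta_\tau=\varphi'*Z_1(\tau\,\cdot)=\tau^{-1}\varphi''*Z_2(\tau\,\cdot),$$
where $Z_1$ and $Z_2$ are the bounded, rapidly decaying first and second primitives of $\delta_0-\zeta$. The integral of this difference against either measure is therefore at most $C(m/\tau+\varepsilon)\min\{1,T/\tau\}$. ∎

The second tool is Duhamel's formula. Suppose that $\partial_zv=\Delta v$, and that $\chi$ is a cut-off function with $\chi v(z)\in\operatorname{Dom}H_U$. Along a path from $z_0$ to $z$ on which the real part does not decrease,
$$\big\|e^{-(z-z_0)H_U}\chi v(z_0)-\chi v(z)\big\|\le\int\big\|[\Delta,\chi]v(z')\big\|\,|\mathrm dz'|.\tag{6.2}$$

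**Step 1: flattening the boundary.** Put $\eta:=h^{-4}$ and $\Sigma:=\{-2h^3<\varrho<\eta\}$, so that $|\Sigma|\le Ch^3|\partial\Omega|$. Let $R:=\sqrt d\,h^9$ and $R':=(d+1)R$. For almost every $x$, the function $\varrho$ has a tangent affine function $\alpha_x\le\varrho$ with unit gradient. Set
$$\operatorname{dev}(x):=\sup_{B(x,R)}(\varrho-\alpha_x).$$

The function $\varrho-\alpha_x$ is convex and non-negative. Its value at $y\in B(x,R)$ is at most its mean over $B(y,dR)$, and hence at most $e$ times its mean over $B(x,R')$. The latter mean equals $(\Delta\varrho*\Gamma_0)(x)$, where $\Gamma_0\ge0$ is supported in $B(0,R')$ and has integral $R'^2/(2d+4)$.

Test the positive measure $\Delta\varrho$ against a trapezoidal function of $\varrho$. By the coarea formula and (4.3),
$$\Delta\varrho\big(\{|\varrho|\le2R'\}\big)\le|\partial\Omega_{3R'}|-|\partial\Omega_{-3R'}|\lesssim R'|\partial\Omega|/r .$$
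Thus $\int_\Sigma\operatorname{dev}\lesssim h^{27}|\partial\Omega|/r=h^{-5}|\partial\Omega|$. So the set $\{x\in\Sigma:\operatorname{dev}(x)>\eta\}$ has measure $\lesssim|\partial\Omega|/h$.

Take a grid of open cubes of side $h^9$. By averaging over its translates, we may assume that the points of $\Sigma$ within distance $h^5$ of the faces have measure at most $2dh^{-4}|\Sigma|\lesssim|\partial\Omega|/h$.

Call a cube *flat* if it contains a point $x$ with $\operatorname{dev}(x)\le\eta$. On each flat cube replace $\varrho$ by one such $\alpha_x$. This gives a function $\tilde\varrho$ with $\varrho-\eta\le\tilde\varrho\le\varrho$. Let $\Omega^+$ and $\Omega^-$ be the interiors of $\{\tilde\varrho<0\}$ and $\{\tilde\varrho<-\eta\}$, respectively. Then
$$\Omega_{-\eta}\subset\Omega^-\subset\Omega\subset\Omega^+\subset\Omega_\eta .$$
By monotonicity, it suffices to prove (6.1) with its left-hand side replaced by $S_T(U)$, for $U=\Omega^\pm$.

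Call $x\in\Sigma\cap\Omega_{-\eta}$ *regular* if $B(x,h^5)$ lies in a flat cube. In that ball $U$ coincides with a half-space $\Pi$. The reflection $x^*$ of $x$ in $\partial\Pi$ satisfies $\big||x-x^*|-2|\varrho(x)|\big|\le2\eta$. The remaining points of $\Sigma$ have measure $\lesssim|\partial\Omega|/h$.

**Step 2: splitting the trace.** Put
$$G(x):=(2\pi h^4)^{-d/4}e^{-|x|^2/4h^4},\qquad\phi_{y,\xi}(x):=e^{i\xi\cdot x}G(x-y).$$
When an operator on $U$ acts on $\phi_{y,\xi}$, restriction to $U$ is understood. By Plancherel's identity,
$$n(y):=\int\langle\Theta(H_U)\phi_{y,\xi},\phi_{y,\xi}\rangle\frac{\mathrm d\xi}{(2\pi)^d}=\int_UG(x-y)^2\,\Theta(H_U)(x,x)\,\mathrm dx .$$
For the free Laplacian the same quantity equals $\gamma$. We have
$$S_T(U)=\int_{\Omega_{-h^3}}n(y)\,\mathrm dy+\int_Ub(x)\,\Theta(H_U)(x,x)\,\mathrm dx,\qquad b(x):=\int_{y\notin\Omega_{-h^3}}G(x-y)^2\,\mathrm dy.\tag{6.3}$$
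The function $b$ is negligible on $\Omega_{-2h^3}$, and $1-b$ is negligible on $\{\varrho>-h^3/2\}$.

**Step 3: the boundary layer.** Let $x$ be regular. The heat kernel of $\Pi$ is $v(z)=g_z(\cdot-x)-g_z(\cdot-x^*)$. Choose $\chi$ supported in $B(x,h^5)$ and equal to $1$ on $B(x,h^5/2)$. As $z\downarrow0$, the difference between $\chi v(z)$ and the heat kernel $k_z(x,\cdot)$ of $U$ tends to $0$ in $L^2(U)$, by the maximum principle.

Apply (6.2) along the path $0\to\frac12\to\frac12+it$, where $|t|\le h^4$. On this path $\operatorname{Re}(1/z)\ge ch^{-8}$, so $v$ and $\nabla v$ have $L^2$ norms at most $e^{-ch^2}$ outside $B(x,h^5/2)$. Hence the heat kernels of $U$ and $\Pi$ with pole $x$ differ by at most $e^{-ch^2}$ in $L^2$, at the times $\frac12$ and $\frac12+it$. By the semigroup property, a bound of the same form holds for their values at $(x,x)$ at time $1+it$.

Apply Lemma 6.1 to the spectral measures of $U$ and $\Pi$ at $(x,x)$, multiplied by $e^{a-E}$. We take $\tau=h^4$, and by (2.1) we may take $m=2e\gamma$. Since $\Theta(H_\Pi)(x,x)=\gamma-\kappa(|x-x^*|)$, we get
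$$\Theta(H_U)(x,x)=\gamma-\kappa(2\varrho(x))+\widetilde O(\gamma h^{-4}).$$
At all other points we use $0\le\Theta(H_U)(x,x)\le e^{a+1}g_1(0)\lesssim\gamma$. With the measure bounds of Step 1, this gives
$$\int_Ub(x)\,\Theta(H_U)(x,x)\,\mathrm dx=\int_\Omega b\,\big(\gamma-\kappa(2\varrho)\big)\,\mathrm dx+\widetilde O(M/h).\tag{6.4}$$

**Step 4: the interior.** Divide $\Omega_{-h^3}$ into shells $\{\rho<-\varrho\le2\rho\}$, where $\rho\in\{h^3,2h^3,4h^3,\dots\}$ and $\rho<r$. Each shell has volume at most $\rho|\partial\Omega|$. Fix $y$ in such a shell, and put $\Lambda:=\min\{h,(r/\rho)^{1/4}\}$.

Call a unit vector $\omega$ *long* if at least one of the points $y\pm\frac12\Lambda\rho\,\omega$ lies in $\Omega_{-\rho/2}$, and *short* otherwise. Let $\vartheta(y)$ be the proportion of short directions.

First let $|\xi|^2\le a+4\le d$. Put $\tau:=\Lambda\rho/(4\sqrt d)$ if $\xi/|\xi|$ is long, and $\tau:=\rho/(4\sqrt d)$ if it is short. By convexity, $y+2t\xi\in\Omega_{-\rho/2}$ for all $t\in[0,\tau]$, or for all $t\in[-\tau,0]$.

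Consider the Gaussian $v(z):=e^{z\Delta}\phi_{y,\xi}$, where $z=s+it$ and $0\le s\le h$. A direct computation shows that $|\nabla v|\le(|\xi|+|x-y|)|v|$, and that $|v|^2$ is at most the normal density with mean and coordinate variance
$$y+\frac{2th^4}{h^4+s}\,\xi\qquad\text{and}\qquad h^4+s+\frac{t^2}{h^4+s}\le\frac{3\rho^2}{h^2}\quad(|t|\le\tau).$$

Choose $\chi$ equal to $1$ on $\Omega_{-\rho/4}$ and supported in $\Omega_{-\rho/8}$, with $|\nabla\chi|+|\Delta\chi|\lesssim1$. For $t$ of the appropriate sign, the mean stays at distance at least $\rho/4$ from $\{\chi\ne1\}$. Therefore (6.2) gives
$$\big|\langle e^{-zH_U}\phi_{y,\xi},\phi_{y,\xi}\rangle-\langle e^{z\Delta}\phi_{y,\xi},\phi_{y,\xi}\rangle\big|\le e^{-ch^2}\tag{6.5}$$
for $z=h$, and for $z=1+it$ with $|t|\le\tau$ and $t$ of that sign. The opposite sign follows by complex conjugation.

Multiply the spectral measures of $\phi_{y,\xi}$ by $e^{a-E}$, and integrate them over $|\xi|^2\le a+4$ with respect to $(2\pi)^{-d}\mathrm d\xi$. Do this separately for long and short directions. By rotation invariance and (2.1), the two resulting free measures are at most $e\gamma\,\mathrm dE$ and $e\gamma\vartheta(y)\,\mathrm dE$. By (6.5) and Lemma 6.1, the contribution of these $\xi$ to $n(y)-\gamma$ is, up to a negligible error,
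$$\lesssim\gamma\Big(\frac1{\Lambda\rho}+\frac{\vartheta(y)}\rho\Big)\min\Big\{1,\frac T\rho\Big\}.\tag{6.6}$$

Next we show that the region $|\xi|^2>a+4$ contributes a negligible amount. Since $k_h\le g_h$, the integral of $\langle e^{-hH_U}\phi_{y,\xi},\phi_{y,\xi}\rangle$ over all $\xi$ is at most its free counterpart. Subtracting (6.5) with $z=h$, we obtain the same comparison over $|\xi|^2>a+4$, up to an error $e^{-ch^2}$. Since $\langle e^{h\Delta}\phi_{y,\xi},\phi_{y,\xi}\rangle\le e^{-(h-1)|\xi|^2}$, the free integral over this region is at most $e^{-(h-2)(a+4)}$. Finally, $\Theta(E)\le e^{h(a+1-E)}$. Thus the contribution, both for $U$ and in the free case, is at most $e^{-3h+2a+8}+e^{-ch^2}$.

It remains to integrate (6.6). If $\omega$ is short for $y$, the chord of $\Omega_{-\rho/2}$ through $y$ in the direction $\omega$ has length at most $\Lambda\rho$. Place the origin at an incentre. The chord length is a concave function on the projection $P$ of $\Omega_{-\rho/2}$ onto $\omega^\perp$, and it is at least $r$ at the origin. It therefore exceeds $\Lambda\rho$ on $(1-\Lambda\rho/r)P$.

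Since $|P|\le|\partial\Omega|$, the short chords in a given direction fill a volume at most $d(\Lambda\rho)^2|\partial\Omega|/r$. Averaging over $\omega$ gives the same bound for the integral of $\vartheta$ over the shell. Summing over the shells, we find
$$\int_{\Omega_{-h^3}}|n(y)-\gamma|\,\mathrm dy\lesssim M\sum_\rho\Big(\frac1h+\Big(\frac\rho r\Big)^{1/4}\Big)\min\Big\{1,\frac T\rho\Big\}+\frac Mh\lesssim\Big(h^{-1/2}+\Big(\frac Tr\Big)^{1/4}\Big)M.\tag{6.7}$$

**Step 5: conclusion.** We have $|\Omega_{-h^3}|=\int_{\mathbb R^d}(1-b)$, and the part of this integral outside $\Omega$ is a negligible multiple of $|\Omega|$. Hence (6.3), (6.4) and (6.7) give
$$S_T(U)=W-\int_\Omega b\,\kappa(2\varrho)\,\mathrm dx$$
up to the error in (6.1). By the decay of $\kappa$, the region $\{\varrho\le-h^3/2\}$ contributes $\widetilde O(M/h)$ to the last integral. In the rest of $\Omega$ we may replace $b$ by $1$. The coarea formula and (4.3) then show that the integral equals $|\partial\Omega|\int_0^\infty\kappa(2t)\,\mathrm dt+\widetilde O(M/h)$. This proves (6.1), and hence Theorem 4.3. ∎

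## §7. Proofs of Theorems 1.1 and 1.2 and of Corollary 1.4

We first check that $K<\infty$. If $r\le2d^A$, then Theorem 1.3 gives $|N-W|\le CW\le Cd^AM$. Otherwise, apply (3.1) and Theorem 4.3 with $T=r/(2d^A)$. This gives $|N-W|\le W/T+CM\le Cd^AM$.

For $0<\sigma\le1$ put
$$\varepsilon(\Omega,\sigma):=\frac1\ell+\sigma+\frac{(1+K)\log d}{\sigma\sqrt d}.$$

**Lemma 7.1.** *Let $\Omega$ be smooth and convex with $\ell\ge1$, and let $T\in[1,d^2\ell]$ be a power of $2$. Then there is $s\in[0,\sigma]$ such that*
$$|S_T(\Omega_s)-\widetilde W(\Omega)|\le C\varepsilon(\Omega,\sigma)M(\Omega).$$

*Proof.* Let $T_0$ be the largest power of $2$ not exceeding $\min\{T,\max\{1,\ell/d^A\}\}$. Use (4.4) if $T_0=1$, and Theorem 4.3 otherwise. Together with (4.2), this gives, for all $s\in[0,\sigma]$,
$$|S_{T_0}(\Omega_s)-\widetilde W(\Omega)|\le C\big(d^{-1/2}+\ell^{-1}+\sigma\big)M .$$
Since $T/T_0\le2d^{A+2}$, at most $C\log d$ doublings lead from $T_0$ to $T$. Adding the estimates of Theorem 4.2, we obtain the required bound on average over $s$. ∎

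*Proof of Theorem 1.2.* We claim that every bounded convex domain satisfies
$$|N-\widetilde W|\le C\varepsilon(\Omega,\sigma)M.\tag{7.1}$$
For $\ell<4$ this follows from Theorem 1.3. Suppose that $\ell\ge4$, let $T\in[d\ell,2d\ell)$ be a power of $2$, and let $\beta$ be as in (3.1).

For the upper bound, take a smooth convex $\Omega'\supset\beta\Omega$ close enough to $\beta\Omega$. Then, for all $s\in[0,\sigma]$,
$$N(\Omega)\le S_T(\Omega'_s),\qquad\widetilde W(\Omega')\le\widetilde W(\Omega)+2M/d .$$
For the lower bound, take a smooth convex $\Omega'\subset(\beta^{-1}\Omega)_{-\sigma}$ close enough to the latter set. Then $\Omega'_s\subset\beta^{-1}\Omega$ for all $s\in[0,\sigma]$. By (3.1) and (4.2),
$$N(\Omega)\ge S_T(\Omega'_s),\qquad\widetilde W(\Omega')\ge\widetilde W(\Omega)-2M/d-\sigma M .$$
In both cases $\ell(\Omega')\ge\ell/2$ and $M(\Omega')\le2M$. Applying Lemma 7.1 to $\Omega'$ proves (7.1).

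Now take $\sigma=1$ in (7.1) when $\ell\ge4$, and use Theorem 1.3 when $\ell<4$. Passing to the supremum over $\Omega$, we get
$$K\le C+C(1+K)\frac{\log d}{\sqrt d}.$$
Since $K$ is finite, it follows that $K\le C$ for all large $d$. Taking $\sigma=d^{-1/5}$ in (7.1) then gives
$$|N-\widetilde W|\le C(\ell^{-1}+d^{-1/5})M .$$
By (4.1), this is the assertion of the theorem. ∎

*Proof of Theorem 1.1.* By Theorem 1.2, there is an absolute constant $q_0\in(0,1)$ such that $N\le(1-q/2)W$ whenever $q\le q_0$ and $d$ is large.

Suppose that $q>q_0$. By (3.3) with $T=a^{1/6}$,
$$N/W\le1-D(\beta\Omega)+Cd^{-1/6}.$$
For large $d$ we have $1/(\beta\ell)\ge q$, by (4.1). Lemma 4.1 then gives $D(\beta\Omega)\ge\frac38\min\{1,q\}$. It remains to choose $d_0$ so large that $Cd_0^{-1/6}\le q_0/24$. ∎

*Proof of Corollary 1.4.* Here $\Omega$ need not be convex. For small $c$, the range of $n$ is empty unless $d$ is large. Rescale so that $\lambda_n=a$, and suppose to the contrary that $W\le n$.

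Let $\Omega^*$ be a ball of the same volume as $\Omega$, and let $R$ be its radius. Since $\Gamma(a+1)\le a^a$,
$$\Big(\frac R{2\sqrt a}\Big)^d\le W\le(cd^{3/4})^d .$$
Hence $\ell(\beta\Omega^*)=\beta R/d\le3cd^{1/4}$.

Among open sets of a given volume, the ball has the largest Dirichlet heat trace [Lut, BLL]. So, by Lemma 4.1,
$$D(\beta\Omega)\ge D(\beta\Omega^*)\ge\tfrac38\min\big\{1,(3cd^{1/4})^{-1}\big\}.$$
If the constant $c$ of the corollary is small enough, the right-hand side is at least $2/T$, where $T$ is as in (3.4). Then (3.4) yields $n\le N\le(1-T^{-2})W<n$, a contradiction. ∎
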